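\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
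\newcommand{\hM}{\hat M}
\newcommand{\hf}{\hat f}
\newcommand{\hF}{\hat F}
\newcommand{\hx}{{\hat x}}
\newcommand{\hm}{{\hat m}}
\newcommand{\hmu}{{\hat\mu}}
\newcommand{\eps}{\varepsilon}

\title[Continuity points of Lyapunov exponents]
{The continuity points of Lyapunov exponents\\ in the $C^0$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the $C^0$-continuity points of the Lyapunov exponents of linear cocycles, in any
dimension and over any ergodic map, invertible or not. More generally, we find all the Lyapunov
spectra that arbitrarily small perturbations of a given cocycle can have: they form a convex polytope.
Over expanding maps, continuity at a gap of the spectrum implies H\"older continuity on a whole
$C^0$-neighborhood.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

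Following ideas of Ma\~n\'e, Bochi~\cite{Boc02} and Bochi, Viana~\cite{BV05} showed that a continuous
cocycle over an invertible ergodic system is a $C^0$-continuity point of the Lyapunov exponents exactly
when its Oseledets splitting is trivial or dominated. Viana, Yang~\cite{VY} discovered that
non-invertible systems have other continuity points. They consider $\SL(2)$-cocycles over an expanding
map with an equilibrium state, and give two sufficient conditions: the cocycle is H\"older, $u$-bunched
and has no $su$-states, or it is $C^{1+\epsilon}$ and has no invariant section.

Here we give a condition that is necessary and sufficient (Theorem~\ref{t.A}). It applies to every
continuous cocycle, in every dimension, over every ergodic map. Roughly speaking, a gap in the spectrum
is unstable if and only if, knowing just the present, one can name a subspace of complementary dimension
that meets the fast Oseledets subspace for almost every past. The theorem contains both the
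Bochi-Viana criterion and the continuity statements of~\cite{VY}.

We deduce it from a description of all the limits of the Lyapunov spectrum at a given cocycle
(Theorem~\ref{t.B}). They form a convex polytope, and each of them is the exact spectrum of continuous
cocycles arbitrarily close to the given one. In higher dimensions irreducibility is no longer the right
hypothesis: there are strongly irreducible locally constant cocycles with simple spectrum for which some
gaps are stable and another one collapses (Example~\ref{ex.tensor}). Finally, for the base systems
of~\cite{VY}, we improve continuity at a point to H\"older continuity on a $C^0$-open set
(Theorem~\ref{t.C}).

Several other sufficient conditions for continuity are known. Andersson, Carrasco, Saghin~\cite{ACS}
obtain $C^1$-continuity of the exponents for a class of conservative endomorphisms of the torus.
Barrientos, Nisoli, Malicet~\cite{BNM} treat quasi-irreducible random maps, also on Grassmannian bundles.
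Freijo, Marin~\cite{FM} extend the theorem of Backes, Brown, Butler~\cite{BBB} to non-uniformly
fiber-bunched $\SL(2)$-cocycles with one uniform holonomy, in the H\"older topology. H\"older moduli of
continuity go back to Le Page~\cite{LeP} for random matrices, and were obtained by Duarte, Klein,
Poletti~\cite{DKP} among typical fiber-bunched H\"older cocycles. Along periodic orbits of large period,
the spectra attained by perturbation were described by Bochi, Bonatti~\cite{BB12}.

Our proof of sufficiency extends the compactness argument of~\cite{VY}, which is in the tradition of
Furstenberg, Kifer~\cite{FK83}. Most of the work goes into necessity. The perturbations
in~\cite{Boc02,BV05} are planned along a whole orbit segment, so that their value at a point depends on
its past. Over a non-invertible map this does not define a cocycle. We construct perturbations that
guess the past instead, and we check that it suffices for the guess to be right once in a while.

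\section{Statement of results}\label{s.statement}

Let $M$ be a compact metric space, $f:M\to M$ be a Borel map and $\mu$ be an ergodic invariant
probability measure. Let $(\hM,\hf,\hmu)$ be the natural extension. Its points are the sequences
$\hx=(\dots,x_{-1},x_0)$ with $f(x_{-n})=x_{-n+1}$, and we call $\hx$ a \emph{past} of $x_0$.
We write $\hmu_x$ for the conditional measure of $\hmu$ on the set of pasts of $x$.

Let $d\ge2$ and $\GL(d)=\GL(d,\RR)$. A \emph{bounded cocycle} is a Borel map $A$ from $M$ to a compact
subset of $\GL(d)$. Put $A^n(x)=A(f^{n-1}(x))\cdots A(x)$. Denote by
$$
\lambda(A)=(\lambda_1\ge\dots\ge\lambda_d)\quad\text{and}\quad\Lambda_k(A)=\lambda_1+\dots+\lambda_k
$$
the Lyapunov spectrum and its partial sums. An index $1\le k<d$ is a \emph{gap} if
$\lambda_k>\lambda_{k+1}$. Then the Oseledets theorem gives an invariant splitting
$$
\RR^d=E^k(\hx)\oplus S^k(x_0),
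$$
where the fast subspace $E^k$ carries the $k$ largest exponents. The slow subspace $S^k=S^k_A$ depends
only on $x_0$. The index $k$ is \emph{dominated} if there are $C>0$ and $0<\tau<1$ such that the singular
values $s_1\ge\dots\ge s_d$ satisfy
\begin{equation}\label{eq.dom}
s_{k+1}(A^n(x))\le C\tau^n s_k(A^n(x))\quad\text{for all $n\ge1$ and $\mu$-almost every $x$.}
\end{equation}
Dominated indices are gaps. A subspace $V\subset\RR^d$ is \emph{compatible} at $x$ if, for every
dominated index $j$, either $V\subset S^j(x)$ or $V\supset S^j(x)$. If no index is dominated, all
subspaces are compatible. Continuity always refers to the space of continuous maps $M\to\GL(d)$ with
the uniform distance $\|B-B'\|_0$.

\begin{main}\label{t.A}
Let $A:M\to\GL(d)$ be continuous and $k$ be a gap of $A$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\Lambda_k$ is continuous at $A$;
\item[(b)] for $\mu$-almost every $x$ and every compatible $V$ of codimension $k$,
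$$\hmu_x\big(\{\hx: V\cap E^k(\hx)\neq0\}\big)=0;$$
\item[(c)] for $\mu$-almost every $x$ and every compatible $V$ of codimension $k$,
$$\hmu_x\big(\{\hx: V\cap E^k(\hx)\neq0\}\big)<1.$$
\end{enumerate}
When they hold, $k$ remains a gap and $\Lambda_k$ is continuous on a neighborhood of $A$.
The whole spectrum $\lambda(\cdot)$ is continuous at $A$ if and only if they hold for every gap of $A$.
\end{main}

Let $\cF$ be the manifold of complete flags $\xi=(\RR^d=\xi^0\supset\xi^1\supset\dots\supset\xi^d=0)$,
indexed by codimension. A flag is \emph{compatible} at $x$ if all its subspaces are, that is, if
$\xi^j=S^j(x)$ for every dominated $j$. For $g\in\GL(d)$, define $\Phi(g,\xi)\in\RR^d$ by
$$
\Phi_{k+1}(g,\xi)+\dots+\Phi_d(g,\xi)=\log|\det(g\mid\xi^k)|\quad\text{for } 0\le k<d.
$$
Then $\Phi(gh,\xi)=\Phi(g,h\xi)+\Phi(h,\xi)$. For $\hmu$-almost every $\hx$ and every $\xi$, the vector
of backward exponents
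$$
\beta(\hx,\xi)=-\lim_n\frac1n\Phi\big(A^n(x_{-n})^{-1},\xi\big)
$$
exists and is a rearrangement of $\lambda(A)$. It records the position of $\xi$ relative to the fast
subspaces $E^k(\hx)$; see Section~\ref{s.states}.

We call a rearrangement $b$ of $\lambda(A)$ \emph{predictable} if for $\mu$-almost every $x$ there is a
compatible flag $\xi$ such that $\beta(\hx,\xi)=b$ for $\hmu_x$-almost every $\hx$.
Let $\cP(A)$ be the convex hull of the predictable rearrangements.

\begin{main}\label{t.B}
Let $A:M\to\GL(d)$ be continuous and $a=(a_1\ge\dots\ge a_d)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $a=\lim_n\lambda(B_n)$ for some continuous cocycles $B_n$ converging uniformly to $A$;
\item[(b)] $a\in\cP(A)$;
\item[(c)] every $C^0$-neighborhood of $A$ contains a continuous $B$ with $\lambda(B)=a$ and
$\det B\equiv\det A$.
\end{enumerate}
\end{main}

Since the perturbations preserve the determinant, both theorems also hold in the space of
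$\SL(d)$-cocycles. For non-ergodic measures see Remark~\ref{r.nonergodic}.

\begin{remark}
If $f$ is invertible then each $\hmu_x$ is a Dirac mass. If a gap $k$ is not dominated then some
compatible $V$ of codimension $k$ meets $E^k$. So Theorem~\ref{t.A} says that the spectrum is
continuous at $A$ if and only if all gaps are dominated, as in~\cite{BV05}.
\end{remark}

\begin{remark}\label{r.sl2}
Let $A$ take values in $\SL(2)$, with $\lambda_1>0$ and no dominated index. The rearrangement
$(-\lambda_1,\lambda_1)$ is predictable exactly when $E^1(\hx)$ is a function of $x_0$. In that case
every exponent in $[0,\lambda_1]$ is attained arbitrarily close to $A$. Otherwise $A$ is a continuity
point. If $A$ is $u$-bunched and $E^1$ is a function of $x_0$, the Dirac masses at $E^1$ form an
$su$-state. This recovers the continuity statement in \cite[Theorem~A]{VY}.
\end{remark}

\begin{example}\label{ex.tensor}
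Take two finitely supported probability measures on $\SL(2)$. Assume that each support contains the
identity and generates an unbounded strongly irreducible group, and that the top exponents of the two
random products are $p>q>0$. Let $A=g\otimes h$ be the corresponding $\SL(4)$-cocycle over the product
of the two one-sided Bernoulli shifts. Its values generate a strongly irreducible group, no index is
dominated, and $\lambda(A)=(p+q,p-q,q-p,-p-q)$. If $u$ and $v$ are the fast lines of the factors then
$$
E^1=u\otimes v,\qquad E^2=u\otimes\RR^2,\qquad E^3=(u^\perp\otimes v^\perp)^\perp.
$$
Under $\hmu_x$ the lines $u$ and $v$ are independent, and their laws have no atoms
(Furstenberg~\cite{Fur}). So a non-zero bilinear form vanishes at $(u,v)$ with probability zero, and
the gaps $1$ and $3$ satisfy condition (b) of Theorem~\ref{t.A}. On the other hand, for any line $w$ the
plane $\RR^2\otimes w$ meets $E^2$ for every past. Hence $\lambda_1$ and $\lambda_4$ are continuous at
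$A$ and $\lambda_2$ is not. The limit spectra are precisely the vectors $(p+q,t,-t,-p-q)$ with
$0\le t\le p-q$.
\end{example}

In the last theorem the base is as in~\cite{VY}.

\begin{main}\label{t.C}
Let $f$ be a topologically mixing uniformly expanding map and $\mu$ be the equilibrium state of a
H\"older potential. Let $A:M\to\GL(d)$ be continuous and $k$ be a gap of $A$.
\begin{enumerate}
\item[(a)] If $\Lambda_k$ is continuous at $A$ then there are $C,\alpha>0$ and a $C^0$-neighborhood
$\cU$ of $A$ such that $|\Lambda_k(B)-\Lambda_k(B')|\le C\|B-B'\|_0^\alpha$ for all $B,B'\in\cU$.
\item[(b)] If $\Lambda_k$ is not continuous at $A$ and $A$ is H\"older, then $\wedge^kA$ has a
continuous invariant proper subbundle $W$ with $\wedge^kE^k(\hx)\subset W(x_0)$ almost everywhere.
\end{enumerate}
\end{main}

For $d=2$, the subbundle $W$ is an invariant section. Thus the continuity statement in
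\cite[Theorem~B]{VY} holds for all H\"older cocycles.

In Section~\ref{s.states} we express $\cP(A)$ in terms of $s$-states and deduce that it contains all the
limit spectra. In Section~\ref{s.chains} we show that, along a known orbit, small perturbations can take
a compatible flag to any other flag. In Section~\ref{s.guess} we dispense with the knowledge of the
past. The three theorems are proved in Sections~\ref{s.B}, \ref{s.A} and~\ref{s.C}.

If $\mu$ has an atom then it lives on a periodic orbit. Then the spectrum is continuous, all gaps are
dominated and $\cP(A)=\{\lambda(A)\}$, so Theorems~\ref{t.A} and~\ref{t.B} are immediate.
In their proofs we assume that $\mu$ is non-atomic.

\section{$s$-states on the flag bundle}\label{s.states}

In this section and the next two, $A$ is any bounded cocycle. A \emph{field} is a Borel map
$\xi:M\to\cF$. It is \emph{invariant} if $A(x)\xi(x)=\xi(f(x))$ almost everywhere, and
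\emph{compatible} if $\xi(x)$ is compatible at almost every $x$. We write
$$
I(A,\xi)=\int\Phi(A(x),\xi(x))\,d\mu(x).
$$

Let us recall two consequences of the Oseledets theorem. Given a regular point $\hx$ and a flag $\xi$,
choose vectors $v_i\in\xi^{i-1}\setminus\xi^i$ such that each $E^k(\hx)$ is spanned by some of them.
The volume spanned by the backward iterates of any subset of this basis is the product of their lengths,
up to a subexponential factor. So $-\beta_i(\hx,\xi)$ is the backward growth rate of $v_i$. It follows
that $\beta=\beta(\hx,\xi)$ is a rearrangement of $\lambda(A)$ and, for every gap $k$,
\begin{equation}\label{eq.position}
\beta_1+\dots+\beta_k\
\begin{cases}
=\Lambda_k(A)&\text{if }\xi^k\cap E^k(\hx)=0,\\
\le\Lambda_k(A)-(\lambda_k-\lambda_{k+1})&\text{otherwise.}
\end{cases}
\end{equation}
In particular, $\beta(\hx,\xi)=\lambda(A)$ if $\xi^k=S^k(x_0)$ for every gap $k$.
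The second consequence follows from the ergodic theorem, applied to $A$ and to its restrictions.

\begin{remark}\label{r.triangular}
If $\xi$ is an invariant field then the exponents of $A$ on $\xi^k$ are the last $d-k$ coordinates of
$I(A,\xi)$. So $I(A,\xi)$ is a rearrangement of $\lambda(A)$. If it is non-increasing then $\xi^k=S^k$
for every gap $k$, and so $\xi$ is compatible.
\end{remark}

Let $\cM$ be the weak$^*$ compact set of probability measures $m$ on $M\times\cF$ with first marginal
$\mu$, and let $m_x$ denote their conditional measures on $\cF$. We call $m\in\cM$ an
\emph{$s$-state} of $A$ if
$$
A(x)_*m_x=m_{f(x)}\quad\text{for $\mu$-almost every $x$.}
$$
Equivalently, $\hm=\int\hmu_x\times m_x\,d\mu(x)$ is invariant under the invertible map
$\hF(\hx,\xi)=(\hf(\hx),A(x_0)\xi)$. Thus this is the notion used in~\cite{VY}. The $s$-state is
\emph{compatible} if $\xi$ is compatible at $x$ for $m$-almost every $(x,\xi)$. We write
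$I(A,m)=\int\Phi(A(x),\xi)\,dm(x,\xi)$.

By a \emph{test function} we mean a bounded function $\psi(x,\xi)$ that is Borel in $x$ and continuous
in $\xi$. By Lusin's theorem, applied to $x\mapsto\psi(x,\cdot)$, the integral of a test function is
continuous on $\cM$. A measure $m\in\cM$ is an $s$-state if and only if
\begin{equation}\label{eq.state}
\int\psi(x,A(x)\xi)\,dm(x,\xi)=\int\Big(\int\psi(x_{-1},\xi)\,d\hmu_y(\hx)\Big)\,dm(y,\xi)
\end{equation}
for every continuous $\psi$, because the right-hand side equals
$\iint\psi(x,\xi)\,dm_{f(x)}(\xi)\,d\mu(x)$. Both sides of \eqref{eq.state} are integrals of test
functions.

\begin{lemma}\label{l.average}
For any field $\zeta$ there is an $s$-state $m$ with
$I(A,m)=\int\beta(\hx,\zeta(x_0))\,d\hmu(\hx)$. For every gap $k$ such that $\zeta^k=S^k$ almost
everywhere, $m$ is carried by $\{\xi^k=S^k(x)\}$.
\end{lemma}

\begin{proof}
Let $\zeta_j(x)=A^j(x)^{-1}\zeta(f^j(x))$ and define $m^n\in\cM$ by
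$m^n_x=\frac1n\sum_{j=1}^n\delta_{\zeta_j(x)}$. As $A(x)\zeta_j(x)=\zeta_{j-1}(f(x))$, the measure
$m^n$ satisfies \eqref{eq.state} up to an error $2\sup|\psi|/n$. So any accumulation point $m$ is an
$s$-state. By the invariance of $\hmu$,
$$
I(A,m^n)=-\int\frac1n\Phi\big(A^n(x_{-n})^{-1},\zeta(x_0)\big)\,d\hmu(\hx),
$$
and the formula follows by bounded convergence. For the last claim, take the distance from $\xi^k$ to
$S^k(x)$ as a test function.
\end{proof}

\begin{proposition}\label{p.polytope}
$\cP(A)=\{I(A,m): m\text{ is a compatible $s$-state}\}$, and this set contains $\lambda(A)$.
\end{proposition}

\begin{proof}
If $b$ is predictable then, by measurable selection, there is a compatible field $\zeta$ with
$\beta(\hx,\zeta(x_0))=b$ almost everywhere. Lemma~\ref{l.average} gives a compatible $s$-state with
$I(A,m)=b$. Since the compatible $s$-states form a convex set, this proves one inclusion.

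Conversely, let $m$ be a compatible $s$-state. The forward time average
$\beta^+(x_0,\xi)=\lim_n\frac1n\Phi(A^n(x_0),\xi)$ agrees $\hm$-almost everywhere with the backward
time average $\beta(\hx,\xi)$. So $\beta^+$ takes finitely many values, and $I(A,m)$ is a convex
combination of those values $b$ that are taken with positive measure. For such $b$, the function
$x\mapsto m_x(\{\beta^+(x,\cdot)=b\})$ is $f$-invariant, hence positive almost everywhere. By Fubini's
theorem, for almost every $x$ there is then a compatible $\xi$ with $\beta(\hx,\xi)=\beta^+(x,\xi)=b$
for $\hmu_x$-almost every $\hx$. Thus $b$ is predictable.

Finally, any flag that contains all the $S^k(x)$ shows that $\lambda(A)$ is predictable.
\end{proof}

\begin{lemma}\label{l.domination}
Let $j$ be dominated for $A$, and let $B_n\to A$ uniformly. Then $j$ is dominated for $B_n$ when $n$ is
large, and $S^j_{B_n}\to S^j_A$ uniformly on a set of full measure.
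\end{lemma}

\begin{proof}
Take a compact set $K\subset\GL(d)$ containing the values of $A$ and of $B_n$ for large $n$. Consider
the cocycle $(g_i)_i\mapsto g_0$ over the shift on $K^\ZZ$. The sequences whose products of consecutive
terms all satisfy the inequality in \eqref{eq.dom}, with index $j$, form a compact invariant set $X$.
By Bochi, Gourmelon~\cite[Theorem~A]{BG}, this uniform gap between singular values implies that there
is a dominated splitting of index $j$ over $X$. It extends to a continuous dominated splitting over the
maximal invariant set $X'$ of a compact neighborhood of $X$ (see \cite[Appendix~B.1]{BDV}).
Along almost every $\hf$-orbit, the sequence of values of $A$ is in $X$. The sequence of values of
$B_n$ is uniformly close to it, and so it is in $X'$ for large $n$. In both cases the weak bundle of the
splitting is the slow subspace $S^j$.
\end{proof}

\begin{proposition}\label{p.usc}
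If bounded cocycles $B_n$ converge uniformly to $A$, and vectors $b^n\in\cP(B_n)$ converge to $b$, then
$b\in\cP(A)$.
\end{proposition}

\begin{proof}
Write $b^n=I(B_n,m^n)$, where $m^n$ is a compatible $s$-state of $B_n$. We may assume that $m^n\to m$
in $\cM$. Passing to the limit in \eqref{eq.state} shows that $m$ is an $s$-state of $A$. In the same
way, $I(A,m)=b$. If $j$ is dominated for $A$ then, by Lemma~\ref{l.domination}, the $m^n$-integral of
the distance from $\xi^j$ to $S^j_A(x)$ tends to zero. So $m$ is compatible.
\end{proof}

\section{Chains of flags}\label{s.chains}

We endow $\cF$ with the distance $\dist(\xi,\eta)=\min\{\|R-\id\|:R\in\SO(d),\ R\xi=\eta\}$.
An \emph{$\eps$-chain} from $\xi_0$ to $\xi_n$ over matrices $g_0,\dots,g_{n-1}$ is a sequence of flags
with
$$
\dist(\xi_i,g_i^{-1}\xi_{i+1})<\eps\quad\text{for }0\le i<n.
$$
Let $\cG_n(\eps)$ be the set of $(\xi;g_0,\dots,g_{n-1})$ such that there are $\eps$-chains from $\xi$
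to \emph{every} flag. It is open, because $\cF$ is compact. Appending any matrix to an element of
$\cG_n(\eps)$ gives an element of $\cG_{n+1}(\eps)$.

\begin{theorem}\label{t.chains}
For every $\eps>0$ and $\mu$-almost every $x$ there is $n\ge1$ such that
$(\xi;A(x),\dots,A(f^{n-1}(x)))\in\cG_n(\eps)$ for every flag $\xi$ compatible at $x$.
\end{theorem}

This is an ergodic counterpart of the description of chain components on flag bundles by Braga Barros,
San Martin~\cite{BS}. Our chains are not allowed to jump in the base, and we give a direct proof.

\subsection{Reduction to simple spectrum}

For $\xi\in\cF$ and $b\in\RR^d$, let $H(\xi,b)$ be the symmetric matrix with eigenvalue $b_i$ on the
line $\xi^{i-1}\cap(\xi^i)^\perp$. Then $e^{H(\xi,b)}$ fixes $\xi$ and
\begin{equation}\label{eq.H}
\Phi(ge^{H(\xi,b)},\xi)=\Phi(g,\xi)+b.
\end{equation}
By Lemma~\ref{l.average} there is an $s$-state $m$ carried by the flags that contain all the $S^k(x)$.
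Choose an ergodic component $\nu$ of $\hm$ that has the same property and projects to $\hmu$.
Write $T=\hF$ and, for $\omega=(\hx,\xi)$ and $t>0$,
$$
\zeta(\omega)=\xi\quad\text{and}\quad D(\omega)=A(x_0)\,e^{tH(\xi,(d,\dots,2,1))}.
$$
The field $\zeta$ is invariant under the cocycle $D$ over $(T,\nu)$. By \eqref{eq.H} and
Remark~\ref{r.triangular}, the exponents of $D$ are the strictly decreasing numbers
$\lambda_i(A)+t(d+1-i)$, and the Oseledets lines $L_1,\dots,L_d$ of $D$ satisfy
$\zeta^k=L_{k+1}\oplus\dots\oplus L_d$.

Fix $0<\theta<1$ such that $\dist(\xi,e^Hg\xi)<\eps$ for all $\xi$ whenever $\|H\|<\theta$ and
$\|g-\id\|<\theta$. We only consider $t<\theta/d$. For $n\ge1$, let $\cQ(\omega,n)$ be the set of
products
$$
D(T^{n-1}\omega)\,g_{n-1}\cdots D(T\omega)\,g_1\,D(\omega)\,g_0
\quad\text{with all }\|g_i-\id\|<\theta.
$$
It is open, and $\cQ(T^n\omega,r)\,\cQ(\omega,n)=\cQ(\omega,n+r)$. For $P\in\cQ(\omega,n)$ and any flag
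$\xi$, the partial products give an $\eps$-chain from $\xi$ to $P\xi$ over
$A(x_0),\dots,A(f^{n-1}(x_0))$.

Choosing a unit vector in each $L_i(\omega)$ gives a basis of $\RR^d$. Let $N^+(\omega)$ and
$N^-(\omega)$ be the groups of unipotent maps that are, respectively, upper and lower triangular in
this basis.

\begin{lemma}\label{l.unipotent}
For $\nu$-almost every $\omega$, any $h^\pm\in N^\pm(\omega)$ and all large $r$,
$$
h^+D^r(T^{-r}\omega)\in\cQ(T^{-r}\omega,r)\quad\text{and}\quad D^r(\omega)\,h^-\in\cQ(\omega,r).
$$
\end{lemma}

\begin{proof}
The map $h^+-\id$ sends each $L_j$ into the sum of the faster lines, and $h^--\id$ sends it into the sum
of the slower lines. The exponents are distinct and the angles of the Oseledets splitting decay at most
subexponentially. Hence $D^r(T^{-r}\omega)^{-1}h^+D^r(T^{-r}\omega)$ and
$D^{r-1}(\omega)h^-D^{r-1}(\omega)^{-1}$ tend to $\id$. Take the former as $g_0$ for the first claim
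and the latter as $g_{r-1}$ for the second one, with all other $g_i=\id$.
\end{proof}

\subsection{Exchanging two consecutive lines}

The next lemma is a version of Ma\~n\'e's argument, as used in~\cite{Boc02,BV05}.

\begin{lemma}\label{l.mane}
There is $\ell\ge1$, depending only on $\theta$, such that if unit vectors $u,v$ satisfy
$\|D^\ell(\omega)v\|\ge\frac12\|D^\ell(\omega)u\|$ then some $P\in\cQ(\omega,\ell+1)$ maps $u$ to a
multiple of $D^{\ell+1}(\omega)v$.
\end{lemma}

\begin{proof}
Let $u_i=D^i(\omega)u$ and $v_i=D^i(\omega)v$. If the lines of $u_i$ and $v_i$ make an angle less than
$\theta$ for some $0\le i\le\ell$, a single rotation $g_i$ suffices. Otherwise, let $p_i$ be the
projection onto $\RR v_i$ that vanishes on $u_i$ and on $\{u_i,v_i\}^\perp$. Its norm is at most
$1/\sin\theta$. Put $\kappa=(\theta/2)\sin\theta$. Take $g_0=\id+(\theta/2)\langle\cdot,u\rangle v$ and
$g_i=\id+\kappa p_i$ for $0<i<\ell$. After $\ell$ steps the image of $u$ is
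$u_\ell+(\theta/2)(1+\kappa)^{\ell-1}v_\ell$. If $\ell$ is large, its angle to $v_\ell$ is less than
$\theta$, and we finish with a rotation $g_\ell$.
\end{proof}

This moves one vector and gives no control on the others. Lemma~\ref{l.unipotent} allows us to turn it
into an exact permutation of all the Oseledets lines. Let $\tau_k$ be the transposition of $k$ and
$k+1$. For $1\le k<d$, let $\Omega_k$ be the set of $\omega$ for which there are $n$ and
$P\in\cQ(\omega,n)$ with
$$
PL_i(\omega)=L_{\tau_k(i)}(T^n\omega)\quad\text{for every }i.
$$
It is $\nu$-measurable, being the projection of a Borel set.

\begin{proposition}\label{p.swap}
If $t$ is small then $\nu(\Omega_k)>0$ for every $k$ that is not dominated for $A$.
\end{proposition}

\begin{proof}
We claim that, for all small $t$, there is a positive measure set of $\omega$ where the hypothesis of
Lemma~\ref{l.mane} holds for some $u\in L_1\oplus\dots\oplus L_k$ and $v\in\zeta^k$. Otherwise, by the
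invariance of these two subspaces and the minimax formula for singular values,
$$
s_{k+1}(D^{j\ell}(\omega))\le2^{-j}s_k(D^{j\ell}(\omega))\quad\text{for all $j\ge1$ and almost every }\omega
$$
along a sequence $t\to0$. As $\ell$ does not depend on $t$, the same holds for $A$. Since $A$ is
bounded, $k$ is then dominated, a contradiction.

Take such an $\omega$ and the product $P$ from Lemma~\ref{l.mane}, and put $n=\ell+1$. Write $P$ in the
Oseledets bases at $\omega$ and $T^n\omega$, and let $\Delta_j$ denote the upper left $j\times j$ minor.
Then $\Delta_k(P)=0$. The set $\{\Delta_k=0\}$ is the image of a vector space under a polynomial map:
write the upper left block as the product of a $k\times(k-1)$ matrix and a $(k-1)\times k$ matrix.
The polynomial $\prod_{j\neq k}\Delta_j$ is non-zero at the permutation matrix of $\tau_k$, which
belongs to this set. So it is non-zero on a dense subset of $\{\Delta_k=0\}$. Since $\cQ(\omega,n)$ is
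open, we may assume that $\Delta_j(P)=0$ if and only if $j=k$.

By the Bruhat decomposition, there are $h^+\in N^+(\omega)$, $h^-\in N^-(T^n\omega)$ and a permutation
$w$ such that $h^-Ph^+$ maps each $L_i(\omega)$ to $L_{w(i)}(T^n\omega)$. The matrices $P$ and $h^-Ph^+$
have the same minors $\Delta_j$. So $w$ preserves $\{1,\dots,j\}$ if and only if $j\neq k$, which means
that $w=\tau_k$. By Lemma~\ref{l.unipotent}, for large $r$,
$$
D^r(T^n\omega)\,h^-Ph^+D^r(T^{-r}\omega)\in\cQ(T^{-r}\omega,n+2r),
$$
and so $T^{-r}\omega\in\Omega_k$. Thus $\bigcup_rT^r(\Omega_k)$ has positive measure.
\end{proof}

\subsection{Proof of Theorem~\ref{t.chains}}

Let $\Omega_0$ be the set of $\omega$ such that $\cQ(\omega,n)\zeta(\omega)=\cF$ for some $n$. For each
$n$ this is an open condition on $\zeta(\omega)$ and the matrices $D(T^i\omega)$, so $\Omega_0$ is
measurable. The orbit $N^+(\omega)\zeta(\omega)$ is the open dense Bruhat cell of $\cF$. By compactness,
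there are finitely many $h_j\in N^+(\omega)$ such that every flag is of the form $gh_j\zeta(\omega)$
with $\|g-\id\|<\theta$. For large $r$, Lemma~\ref{l.unipotent} shows that all the products
$D(\omega)gh_jD^r(T^{-r}\omega)$ are in $\cQ(T^{-r}\omega,r+1)$. So $T^{-r}\omega\in\Omega_0$, and
consequently $\nu(\Omega_0)>0$.

Fix $t$ as in Proposition~\ref{p.swap}. By ergodicity, the forward orbit of almost every
$\omega$ visits $\Omega_0$, and each $\Omega_k$ with $k$ not dominated, infinitely many times.
For a permutation $w$, let $\zeta_w$ be the $D$-invariant field given by
$\zeta_w^k=\bigoplus_{i>k}L_{w(i)}$.

Let $\xi$ be compatible at the base point $x_0$ of such an $\omega$. By the Bruhat decomposition,
$h^-\xi=\zeta_w(\omega)$ for some $h^-\in N^-(\omega)$ and some $w$. If $k$ is dominated then
$\xi^k=\zeta^k(\omega)$, and $h^-$ preserves this subspace. So $w$ preserves $\{1,\dots,k\}$ for every
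dominated $k$. Hence $w^{-1}$ is a product of transpositions $\tau_k$ with $k$ not dominated.

Now we concatenate perturbed products. By Lemma~\ref{l.unipotent}, a first one takes $\xi$ to
$\zeta_w$. Following $D$ until the next visit to $\Omega_k$, we can then pass from $\zeta_w$ to
$\zeta_{\tau_kw}$. After finitely many such moves we reach $\zeta$. From the next visit to $\Omega_0$
we reach all flags. This shows that $(\xi;A(x_0),\dots,A(f^{n-1}(x_0)))\in\cG_n(\eps)$ for some $n$.

The sets of flags $\xi$ with this last property are open and increase with $n$, and the compatible flags
form a compact set. So a single $n$ works for all of them. The conclusion depends only on $x_0$, and
$\nu$ projects to $\mu$. This completes the proof.

\section{Perturbations that do not depend on the past}\label{s.guess}

A field $\eta$ is \emph{$\eps$-invariant} for a cocycle $B$ if
$\dist(\eta(x),B(x)^{-1}\eta(f(x)))<\eps$ almost everywhere. The main result of this section trades a
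large error on a small set for a small error everywhere.

\begin{theorem}\label{t.repair}
Given a bounded cocycle $A$ and $0<\eps<1$, there is $\delta>0$ with the following property. Let $\xi$
be a compatible field for $A$, and $B$ be a bounded cocycle, such that
$$
N=\{x:B(x)\neq A(x)\text{ or }A(x)\xi(x)\neq\xi(f(x))\}
$$
has measure less than $\delta$. Then $B$ has an $\eps$-invariant field $\eta$ with
$\mu(\{\eta\neq\xi\})<\eps$.
\end{theorem}

We obtain $\eta(x)$ from $\eta(f(x))$ by a rule that depends only on $x$. Orbits are cut into windows
of length $n$. In each window we bet on one of finitely many approximate descriptions of the matrices
and of the target flag, and we follow a chain designed for that description. When the bet is right,
$\eta$ lands on $\xi$ regardless of its previous values. This makes $\eta$ well defined, as in the
coupling from the past of Propp, Wilson~\cite{PW}.

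\subsection{Proof of Theorem~\ref{t.repair}}

\subsubsection*{Constants}
By Theorem~\ref{t.chains} there are $n$ and a Borel set $G$ with $\mu(G)>1-\eps/8$ such that
$(\zeta;A(x),\dots,A(f^{n-1}(x)))\in\cG_n(\eps/2)$ for all $x\in G$ and all $\zeta$ compatible at $x$.
Let $K\subset\GL(d)$ be a compact set containing the values of $A$. Take $0<\rho<\eps/4$ such that
$\dist(g^{-1}\zeta,h^{-1}\zeta)<\eps/4$ for all flags $\zeta$ and all $g,h\in K$ with $\|g-h\|<\rho$.
Choose finitely many \emph{models}
$$
(\zeta_l;g_{l,0},\dots,g_{l,n-1})\in\cG_n(\eps/2)\cap(\cF\times K^n),\qquad l=1,\dots,L,
$$
such that every element of that set is at distance less than $\rho$ from some model, in each
coordinate. Take $J$ with $(1-1/L)^{J/2}<\eps/4$ and let
$$
\delta=\frac{\eps}{8(J+1)n}.
$$

Let $\xi$ and $B$ be as in the statement. We say that $x$ \emph{fits} the model $l$ if
$(\xi(x);A(x),\dots,A(f^{n-1}(x)))$ is at distance less than $\rho$ from it, in each coordinate. Almost
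every point of $G$ fits some model. Let $U_{l,i}$ be the set of endpoints of $\eps/2$-chains from
$\zeta_l$ over $g_{l,0},\dots,g_{l,i-1}$. Then $U_{l,0}=\{\zeta_l\}$, the set $U_{l,i}$ is open for
$i\ge1$, and $U_{l,n}=\cF$. If $x$ fits the model $l$ then, by the choice of $\rho$,
\begin{equation}\label{eq.fit}
\dist\big(U_{l,i},A(f^i(x))^{-1}\zeta\big)<3\eps/4\quad\text{for all $0\le i<n$ and $\zeta\in U_{l,i+1}$.}
\end{equation}

\subsubsection*{Windows}
Take a Borel set $Z$ with $0<\mu(Z)<\delta$, and let $t(x)=\min\{j\ge0:f^j(x)\in Z\}$. This is finite
almost everywhere, and $t(f(x))=t(x)-1$ for $x\notin Z$. Choose $0\le p<n$ such that
$$
Y=\{x:t(x)+p\equiv0 \bmod n\}\quad\text{satisfies}\quad\mu(Y\setminus G)\le\frac{\eps}{8n}.
$$
Write $t(x)+p=nq(x)-i(x)$ with $0\le i(x)<n$. Along an orbit segment that avoids $Z$, the position $i$
runs cyclically through $0,1,\dots,n-1$. It vanishes on $Y$, and the window number $q$ drops by one
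each time the orbit enters $Y$.

\subsubsection*{The rule}
Let $(l_q)_{q\ge0}$ be a sequence in $\{1,\dots,L\}$, to be chosen below. Given $x\in M$ and
$\zeta\in\cF$, put $\zeta'=B(x)^{-1}\zeta$ and define $\Gamma_x(\zeta)$ by the first of the following
cases that applies.
\begin{enumerate}
\item If $\dist(\xi(x),\zeta')<\eps$ then $\Gamma_x(\zeta)=\xi(x)$.
\item If $i(x)\ge1$ and $U_{l_{q(x)},i(x)}$ meets the open $\eps$-ball around $\zeta'$, then
$\Gamma_x(\zeta)$ is the first term of a fixed dense sequence in $\cF$ that lies in the intersection.
\item Otherwise, $\Gamma_x(\zeta)=\zeta'$.
\end{enumerate}
This is a Borel function of $(x,\zeta)$, and $\dist(\Gamma_x(\zeta),B(x)^{-1}\zeta)<\eps$ always.

Call $x$ a \emph{reset point} if $x\in Y$, the points $x,\dots,f^{n-1}(x)$ are outside $N\cup Z$, and
$x$ fits the model $l=l_{q(x)}$. We claim that then
\begin{equation}\label{eq.reset}
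\Gamma_x\circ\Gamma_{f(x)}\circ\dots\circ\Gamma_{f^{n-1}(x)}\text{ is constant, equal to }\xi(x).
\end{equation}
Indeed, take any $\eta_n\in\cF=U_{l,n}$ and define $\eta_i=\Gamma_{f^i(x)}(\eta_{i+1})$. If
$\eta_{i+1}=\xi(f^{i+1}(x))$ then case (1) gives $\eta_i=\xi(f^i(x))$, because $f^i(x)\notin N$. If
$\eta_{i+1}\in U_{l,i+1}$ and $i\ge1$ then, by \eqref{eq.fit}, case (1) or case (2) applies. By
descending induction, $\eta_1=\xi(f(x))$ or $\eta_1\in U_{l,1}$. Either way case (1) applies at the
last step, by \eqref{eq.fit} and $\dist(\zeta_l,\xi(x))<\eps/4$. This proves \eqref{eq.reset}.

\subsubsection*{Choice of the bets}
Call $x$ \emph{good} if the points $f^j(x)$ with $0\le j<(J+1)n$ are outside $N\cup Z$, and at most
$J/2$ of those with $0\le j<Jn$ are in $Y\setminus G$. By the invariance of $\mu$ and Markov's
inequality, the points that are not good have measure at most
$$
2\delta(J+1)n+\frac2J\cdot Jn\cdot\frac{\eps}{8n}=\frac\eps2.
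$$
If $x$ is good then exactly $J$ of the points $f^j(x)$, $0\le j<Jn$, are in $Y$, and they have distinct
window numbers. At least $J/2$ of them are in $G$, and so (ignoring a null set) they fit some model.
If the $l_q$ are chosen independently and uniformly at random, the probability that none of them is a
reset point is at most $(1-1/L)^{J/2}<\eps/4$. By Fubini's theorem we may fix $(l_q)_q$ such that the
set $M'$ of good points $x$ having a reset point $f^j(x)$ with $0\le j<Jn$ satisfies $\mu(M')>1-\eps$.

\subsubsection*{Conclusion}
In particular, the reset points have positive measure, and so almost every forward orbit contains one.
Fix any flag $\zeta$. By \eqref{eq.reset}, for almost every $x$ the sequence
$\Gamma_x\circ\dots\circ\Gamma_{f^j(x)}(\zeta)$ is eventually constant. Its limit $\eta(x)$ satisfies
$\eta(x)=\Gamma_x(\eta(f(x)))$, so $\eta$ is $\eps$-invariant for $B$. Moreover, $\eta=\xi$ at reset
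points and, for $x\notin N$, the equality $\eta(f(x))=\xi(f(x))$ implies $\eta(x)=\xi(x)$. Hence
$\eta=\xi$ almost everywhere on $M'$. The theorem is proved.

\subsection{From $s$-states to invariant fields}

First we remove the randomness from an $s$-state, in the spirit of Dvoretzky, Wald,
Wolfowitz~\cite{DWW}.

\begin{lemma}\label{l.purify}
For any $b\in\cP(A)$ and $\delta>0$ there is a compatible field $\xi$ such that $\|I(A,\xi)-b\|<\delta$
and $A(x)\xi(x)=\xi(f(x))$ outside a set of measure less than $\delta$.
\end{lemma}

\begin{proof}
Write $b=I(A,m)$ with $m$ a compatible $s$-state. Choose a Borel map $\Theta:M\times[0,1]\to\cF$ such
that $\Theta(y,\cdot)$ sends Lebesgue measure to $m_y$. Take $Z$ with $0<\mu(Z)<\delta$, let $t(x)$ be
its first hitting time, as above, and put $r(x)=f^{t(x)}(x)$. The measure $r_*\mu$ is absolutely
continuous with respect to $\mu$, hence non-atomic. So, given $\gamma>0$, we may split $Z$ into finitely
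many sets $Z_i$ with $\mu(r^{-1}(Z_i))<\gamma$. Let $u_i$ be independent uniform random variables in
$[0,1]$ and define
$$
\xi(x)=A^{t(x)}(x)^{-1}\Theta(r(x),u_i)\quad\text{if }r(x)\in Z_i.
$$
Then $A(x)\xi(x)=\xi(f(x))$ for almost every $x\notin Z$. Since $m$ is an $s$-state, the law of
$\xi(x)$ is $m_x$ for almost every $x$. So $\xi$ is almost surely compatible, and the mean of
$I(A,\xi)$ is $b$. The sets $r^{-1}(Z_i)$ give independent contributions to $I(A,\xi)$. Thus the mean
of $\|I(A,\xi)-b\|^2$ is at most $\gamma\sup_{x,\zeta}\|\Phi(A(x),\zeta)\|^2$, which is less than
$\delta^2$ for small $\gamma$.
\end{proof}

By an \emph{$\eps$-correction} we mean a Borel map $X$ from $M$ to the traceless matrices of norm at
most $\eps$. Note that every $b\in\cP(A)$ satisfies
\begin{equation}\label{eq.sum}
b_1+\dots+b_d=\int\log|\det A|\,d\mu.
\end{equation}

\begin{lemma}\label{l.correct}
Given a compact set $K\subset\GL(d)$ and $\eps>0$, there is $\gamma>0$ such that the following holds.
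Suppose that $A$ takes values in $K$, that $\eta$ is $\gamma$-invariant for $A$, and that $b\in\RR^d$
satisfies \eqref{eq.sum} and $\|I(A,\eta)-b\|<\gamma$. Then there is an $\eps$-correction $X$ such that
$\eta$ is invariant for $Ae^X$ and $I(Ae^X,\eta)=b$.
\end{lemma}

\begin{proof}
Choose measurably $R(x)\in\SO(d)$ with $\|R(x)-\id\|<\gamma$ and
$R(x)\eta(x)=A(x)^{-1}\eta(f(x))$ almost everywhere. Then $\eta$ is invariant for $AR$. The coordinates
of $c=b-I(AR,\eta)$ add up to zero, and $c$ is uniformly small when $\gamma$ is small. So
$Re^{H(\eta,c)}$ has determinant $1$ and is uniformly close to $\id$. Let $X$ be its logarithm and use
\eqref{eq.H}.
\end{proof}

\begin{proposition}\label{p.measurable}
For any $b\in\cP(A)$ and $\eps>0$ there is an $\eps$-correction $X$ such that $Ae^X$ has an invariant
field $\eta$ with $I(Ae^X,\eta)=b$.
\end{proposition}

\begin{proof}
Given a small $\gamma>0$, take $\delta<\gamma$ as in Theorem~\ref{t.repair}, with $\gamma$ in the role
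of $\eps$. Then take $\xi$ as in Lemma~\ref{l.purify}. The theorem, with $B=A$, gives a
$\gamma$-invariant field $\eta$ with $\mu(\{\eta\neq\xi\})<\gamma$. So $\|I(A,\eta)-b\|$ is bounded by a
constant multiple of $\gamma$. For small $\gamma$, Lemma~\ref{l.correct} applies.
\end{proof}

\begin{corollary}\label{c.sort}
The non-increasing rearrangement of any $b\in\cP(A)$ belongs to $\cP(A)$.
\end{corollary}

\begin{proof}
By Proposition~\ref{p.measurable} and Remark~\ref{r.triangular}, it is the spectrum of bounded cocycles
arbitrarily close to $A$. Apply Propositions~\ref{p.polytope} and~\ref{p.usc}.
\end{proof}

\section{Proof of Theorem~\ref{t.B}}\label{s.B}

Clearly (c) implies (a), and (a) implies (b) by Propositions~\ref{p.polytope} and~\ref{p.usc}.
Assume (b). Proposition~\ref{p.measurable} realizes $a$ by a measurable perturbation. Making the
perturbation continuous spoils the invariant field on a small set. We repair it by a smaller
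perturbation, and iterate.

Fix $\eps>0$ and let $\eps_j=2^{-j}\eps$. Take a compact set $K\subset\GL(d)$ containing all the
products $A(x)e^{Y_0}\cdots e^{Y_j}$ with $\|Y_i\|\le\eps_i$. We construct continuous cocycles $A_j$,
$\eps_j$-corrections $X_j$ and fields $\xi_j$, for $j\ge0$, such that $A_0=A$ and
\begin{enumerate}
\item[(i)] $\xi_j$ is invariant for $B_j=A_je^{X_j}$, and $I(B_j,\xi_j)=a$;
\item[(ii)] $A_{j+1}=A_je^{Y_j}$ for some continuous $\eps_j$-correction $Y_j$;
\item[(iii)] $\mu(\{\xi_{j+1}\neq\xi_j\})<2^{-j}$.
\end{enumerate}
Proposition~\ref{p.measurable} provides $X_0$ and $\xi_0$. Suppose that $A_j$, $X_j$ and $\xi_j$ are
given. Since $a$ is non-increasing, Remark~\ref{r.triangular} shows that $\xi_j$ is compatible for
$B_j$, even if $B_j$ has more dominated indices than $A$. Take a small $0<\gamma<2^{-j}$, and let
$\delta<\gamma$ be given by Theorem~\ref{t.repair} for the cocycle $B_j$ and the number $\gamma$.
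By the theorems of Lusin and Tietze, there is a continuous $\eps_j$-correction $Y_j$ that agrees with
$X_j$ outside a set of measure less than $\delta$. Define $A_{j+1}$ by (ii).

Theorem~\ref{t.repair} gives a field $\xi_{j+1}$ which is $\gamma$-invariant for $A_{j+1}$ and differs
from $\xi_j$ on a set of measure less than $\gamma$. So (iii) holds and
$$
\|I(A_{j+1},\xi_{j+1})-a\|\le4\gamma\sup_{K\times\cF}\|\Phi\|.
$$
Also, $\det A_{j+1}=\det A$. If $\gamma$ was chosen small enough, Lemma~\ref{l.correct} gives an
$\eps_{j+1}$-correction $X_{j+1}$ satisfying (i). This completes the induction.

By (ii), the $A_j$ converge uniformly to a continuous cocycle $B$ with $\det B=\det A$ and
$\|A^{-1}B-\id\|_0\le e^{2\eps}-1$. The $B_j$ converge uniformly to $B$ as well. By (iii) and the
Borel-Cantelli lemma, for almost every $x$ the sequence $\xi_j(x)$ is eventually equal to some
$\xi(x)$. By (i), the field $\xi$ is invariant for $B$ and $I(B,\xi)=a$. Remark~\ref{r.triangular}
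gives $\lambda(B)=a$, which proves (c).

\section{Proof of Theorem~\ref{t.A}}\label{s.A}

Every $b\in\cP(A)$ satisfies $b_1+\dots+b_k\le\Lambda_k(A)$. We show that each of the conditions in the
theorem is equivalent to
\begin{enumerate}
\item[(d)] $b_1+\dots+b_k=\Lambda_k(A)$ for every $b\in\cP(A)$.
\end{enumerate}

It is clear that (b) implies (c). Assume (c) and let $b$ be predictable. For a typical $x$, take a
compatible flag $\xi$ with $\beta(\cdot,\xi)=b$ at $\hmu_x$-almost every point. By (c), $\xi^k$ is
transverse to $E^k$ for a positive measure set of pasts. So \eqref{eq.position} gives
$b_1+\dots+b_k=\Lambda_k(A)$, and (d) follows.

Suppose that (b) fails. Every compatible subspace is part of a compatible flag. So, by measurable
selection, there is a compatible field $\zeta$ such that $\zeta^k(x_0)\cap E^k(\hx)\neq0$ on a set of
positive $\hmu$-measure. By Lemma~\ref{l.average} and Proposition~\ref{p.polytope}, the vector
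$\int\beta(\hx,\zeta(x_0))\,d\hmu$ is in $\cP(A)$. By \eqref{eq.position}, it violates (d). Thus (b),
(c) and (d) are equivalent.

By Theorem~\ref{t.B}, (d) implies (a). Conversely, suppose that $b\in\cP(A)$ violates (d). Since $k$ is
a gap, for small $t>0$ the first $k$ coordinates of $(1-t)\lambda(A)+tb\in\cP(A)$ are its $k$ largest
ones. So its non-increasing rearrangement $a$ satisfies $a_1+\dots+a_k<\Lambda_k(A)$. By
Corollary~\ref{c.sort} and Theorem~\ref{t.B}, $a$ is the spectrum of continuous cocycles arbitrarily
close to $A$. Hence (a) fails.

Now assume that these conditions hold. Each $\Lambda_j(B)=\inf_n\frac1n\int\log\|\wedge^jB^n\|\,d\mu$
is upper semicontinuous. So $\lambda_k-\lambda_{k+1}=2\Lambda_k-\Lambda_{k-1}-\Lambda_{k+1}$ (with
$\Lambda_0=0$) is larger than some $c>0$ near $A$. Suppose that discontinuity points $B_n$ of
$\Lambda_k$ converge to $A$. For large $n$, condition (d) fails for some predictable rearrangement
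$b^n$ of $\lambda(B_n)$, and then $b^n_1+\dots+b^n_k\le\Lambda_k(B_n)-c$. By Proposition~\ref{p.usc},
any accumulation point of $(b^n)_n$ contradicts (d) for $A$. So $\Lambda_k$ is continuous near $A$.

Finally, if (d) holds for every gap then $\lambda(A)$ is the only predictable rearrangement. By
Theorem~\ref{t.B}, the spectrum is then continuous at $A$. The converse is obvious. This proves
Theorem~\ref{t.A}.

\begin{remark}\label{r.nonergodic}
If $\mu$ is not ergodic, the integrated sum $\Lambda_k(\cdot,\mu)$ is continuous at $A$ if and only if
$\Lambda_k(\cdot,\nu)$ is continuous at $A$ for almost every ergodic component $\nu$. The ``if'' part
is bounded convergence. Conversely, suppose that
$\liminf_{B\to A}\Lambda_k(B,\nu)<\Lambda_k(A,\nu)-c$ for a set of components of weight $c'>0$, with
$c>0$. By upper semicontinuity, for each of them a drop larger than $c$ occurs at some $Ae^X$, where
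$X$ belongs to a fixed countable dense family of continuous maps with $\|X\|_0\le\eps$. Using the first
such map on each of these components, and $X=0$ on the others, we get a Borel $X$ that lowers
$\Lambda_k(\cdot,\mu)$ by at least $cc'$. By the infimum formula above, a drop of $cc'/2$ persists when
$X$ is replaced by a continuous map with the same bound that agrees with it outside a small enough set.
\end{remark}

\section{Proof of Theorem~\ref{t.C}}\label{s.C}

We use the following standard facts (see \cite[Chapters~11 and~12]{VO}). The measure $\mu$ has full
support, and every non-empty open set is mapped onto $M$ by some iterate of $f$. There is a positive
H\"older function $p$ with $\sum_{f(x)=y}p(x)=1$ such that the operator
$\cL\psi(y)=\sum_{f(x)=y}p(x)\psi(x)$ preserves continuous functions, and $\cL^n\psi\to\int\psi\,d\mu$
uniformly for every continuous $\psi$. For every $y$, we may take $\hmu_y$ to be the law of the Markov
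chain that starts at $y$ and moves to each pre-image $x$ with probability $p(x)$.

\subsection{The modulus of continuity}

We adapt the method of Le Page~\cite{LeP}. For subspaces $V,V'$ of codimension $k$, let $\varrho(V,V')$
be the sine of the angle between the lines $\wedge^{d-k}V$ and $\wedge^{d-k}V'$. This is a distance, and
$\varrho(g^{-1}V,g^{-1}V')\le e^{\Psi(g,V,V')}\varrho(V,V')$, where
$$
\Psi(g,V,V')=\log\|\wedge^2(\wedge^{d-k}g^{-1})\|-\log|\det(g^{-1}\mid V)|-\log|\det(g^{-1}\mid V')|.
$$
For a dominated index $j$, the inequality \eqref{eq.dom} now holds at every point. So $S^j$ extends to
a continuous invariant subbundle over $M$, the uniform limit of the sums of the $d-j$ most contracted
singular directions of $A^n(x)$; see~\cite{BG}. Hence the set $\cC$ of pairs $(y,V)$, with $V$ of
codimension $k$ and compatible at $y$, is compact.

\begin{lemma}\label{l.contract}
If $\Lambda_k$ is continuous at $A$ then there is $n\ge1$ such that
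\begin{equation}\label{eq.contract}
\int\Psi(A^n(x_{-n}),V,V')\,d\hmu_y(\hx)<-1\quad\text{whenever }(y,V),(y,V')\in\cC.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi=-(\lambda_{k+1}+\dots+\lambda_d)$. Consider the Markov operator
$Q\psi(y,V)=\sum_{f(x)=y}p(x)\psi(x,A(x)^{-1}V)$ on the continuous functions on $\cC$, and the function
$\phi(x,V)=-\log|\det(A(x)\mid V)|$. Then
$$
\phi_n(y,V):=\frac1n\sum_{i=1}^nQ^i\phi(y,V)=\frac1n\int\log|\det(A^n(x_{-n})^{-1}\mid V)|\,d\hmu_y(\hx).
$$
By Theorem~\ref{t.A}(b) and \eqref{eq.position}, this tends to $\chi$ for $\mu$-almost every $y$ and
every compatible $V$. Any $Q$-stationary probability measure projects to an $\cL$-stationary one, that
is, to $\mu$. So it gives $\phi$ the integral $\chi$. It follows that $\phi_n\to\chi$ uniformly on
$\cC$. Indeed, for any points $z_n\in\cC$, the accumulation points of
$\frac1n\sum_{i=1}^n(Q^*)^i\delta_{z_n}$ are stationary.

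The functions $u_n(x)=\log\|\wedge^2(\wedge^{d-k}A^n(x)^{-1})\|$ are continuous and subadditive, and
$\frac1n\int u_n\,d\mu\to2\chi-(\lambda_k-\lambda_{k+1})$. Fix $q$ with $\frac1q\int u_q\,d\mu<2\chi$.
Then
$$
\frac1{jq}\int u_{jq}(x_{-jq})\,d\hmu_y(\hx)\le\frac1{jq}\sum_{i=1}^j\cL^{iq}u_q(y),
$$
and the right-hand side tends to $\frac1q\int u_q\,d\mu$ uniformly in $y$. So \eqref{eq.contract} holds
for $n=jq$ with $j$ large.
\end{proof}

Let us prove part (a). The left-hand side of \eqref{eq.contract} is continuous in $(A,y,V,V')$. So the
inequality remains true for all cocycles $B$ in a neighborhood $\cU$ of $A$, and all $(y,V)$, $(y,V')$
in a neighborhood $\cC'$ of $\cC$. Shrinking $\cU$, we may assume that $k$ is a gap of every $B\in\cU$.
By Lemma~\ref{l.domination}, and since the slow subspaces of $B$ are nested, we may also assume that
$(y,S^k_B(y))\in\cC'$ almost everywhere. Let $c\ge1$ be a bound for $|\Psi(B^n(x),\cdot,\cdot)|$ over
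$B\in\cU$ and $x\in M$, and put $\alpha=1/(2c^2)$. From $e^s\le1+s+s^2$ for $|s|\le1$ we get
$$
\int e^{\alpha\Psi(B^n(x_{-n}),V,V')}\,d\hmu_y(\hx)\le1-\frac\alpha2
\quad\text{for }B\in\cU\text{ and }(y,V),(y,V')\in\cC'.
$$
Given $B,B'\in\cU$, let $r(x)=\varrho(S^k_B(x),S^k_{B'}(x))\le1$. By the invariance of the slow
subspaces,
$$
r(x_{-n})\le e^{\Psi(B^n(x_{-n}),S^k_B(x_0),S^k_{B'}(x_0))}\,r(x_0)+C_1\|B-B'\|_0,
$$
where $C_1$ depends only on $n$ and $\cU$. Raising to the power $\alpha$ and integrating,
$$
\int r^\alpha\,d\mu\le\Big(1-\frac\alpha2\Big)\int r^\alpha\,d\mu+C_1^\alpha\|B-B'\|_0^\alpha.
$$
Thus $\int r\,d\mu\le\int r^\alpha\,d\mu\le(2/\alpha)C_1^\alpha\|B-B'\|_0^\alpha$. Finally,
$$
\Lambda_k(B)=\int\big(\log|\det B(x)|-\log|\det(B(x)\mid S^k_B(x))|\big)\,d\mu(x),
$$
and the integrand is a Lipschitz function of the matrix and the subspace. This proves (a).

\subsection{The invariant subbundle}

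We need Ruelle's perturbation theorem \cite[Theorem~4.1]{Rue}, in the following form. Let
$(g_n)_{n\ge1}$ be a sequence in a compact subset of $\GL(d)$ and $P_n=g_n\cdots g_1$. Suppose that
$(P_n^*P_n)^{1/2n}$ converges, and let $\kappa>0$. Then, for every sequence $(g'_n)_n$ with
$\sup_ne^{\kappa n}\|g'_n-g_n\|$ small enough, the corresponding limit exists and has the same
eigenvalues, and its eigenspaces depend continuously on $(g'_n)_n$ for this distance.

For $g_n=A(x_{-n})^{-1}$, the subspace $E^k(\hx)$ corresponds to the $k$ smallest eigenvalues of the
limit. We use this to define the line $e(\hx)=\wedge^kE^k(\hx)$ at every $\hx$ where the limit exists
and has the typical eigenvalues.

Let $W(x)$ be the smallest subspace of $\wedge^k\RR^d$ that contains $e(\hx)$ for $\hmu_x$-almost every
$\hx$. It is measurable, being the image of the $\hmu_x$-average of the orthogonal projections onto
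$e(\hx)$. Since $\hf_*\hmu_x\ll\hmu_{f(x)}$, we have $\wedge^kA(x)W(x)\subset W(f(x))$. By ergodicity,
$\dim W$ is constant almost everywhere, and so $W$ is invariant. Under the hypothesis of (b),
Theorem~\ref{t.A} gives a positive measure set of points $x$ for which some $V$ of codimension $k$ meets
$\hmu_x$-almost every $E^k(\hx)$. Then the exterior product with $\wedge^{d-k}V$ vanishes on $W(x)$.
So $W$ is proper.

It remains to prove that $W$ has a continuous version. Fix a typical $x$. For $y$ close to $x$, each
past $\hx$ of $x$ determines a past $h_y(\hx)$ of $y$ along the same inverse branches. These branches
contract exponentially and $p$ is H\"older, so $(h_y)_*\hmu_x$ is equivalent to $\hmu_y$. By Fubini's
theorem, for $\hmu_x$-almost every $\hx$ we have $e(h_y(\hx))\subset W(y)$ for almost every $y$ near
$x$. Choose $\dim W$ such pasts $\hx^i$ whose lines $e(\hx^i)$ span $W(x)$. As $A$ is H\"older, Ruelle's
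theorem shows that the maps $y\mapsto e(h_y(\hx^i))$ are defined and continuous near $x$. So on some
open neighborhood $U$ of $x$ they span a continuous subbundle that agrees with $W$ almost everywhere.

Take $n$ with $f^n(U)=M$. Every point has a neighborhood that is mapped into $U$ by an inverse branch
of $f^n$, and these branches preserve the measure class of $\mu$. By invariance, $W$ has a continuous
version near every point. As $\mu$ has full support, these versions agree on overlaps and define a
continuous invariant subbundle over $M$. This proves (b).

\begin{thebibliography}{99}

\bibitem{ACS} M.~Andersson, P.~D. Carrasco, R.~Saghin,
\emph{Non-uniformly hyperbolic endomorphisms}, arXiv:2206.08295.

\bibitem{BBB} L.~Backes, A.~Brown, C.~Butler,
\emph{Continuity of Lyapunov exponents for cocycles with invariant holonomies},
J. Mod. Dyn. 12 (2018).

\bibitem{BNM} P.~G. Barrientos, I.~Nisoli, D.~Malicet,
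\emph{(co)Quasi-irreducible and (co)expanding random maps}, arXiv:2608.18372.

\bibitem{Boc02} J.~Bochi, \emph{Genericity of zero Lyapunov exponents},
Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{BB12} J.~Bochi, C.~Bonatti, \emph{Perturbation of the Lyapunov spectra of periodic orbits},
Proc. London Math. Soc. 105 (2012).

\bibitem{BG} J.~Bochi, N.~Gourmelon, \emph{Some characterizations of domination},
Math. Z. 263 (2009).

\bibitem{BV05} J.~Bochi, M.~Viana,
\emph{The Lyapunov exponents of generic volume-preserving and symplectic maps},
Ann. of Math. 161 (2005).

\bibitem{BDV} C.~Bonatti, L.~J. D\'\i az, M.~Viana,
\emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem{BS} C.~J. Braga Barros, L.~A.~B. San Martin,
\emph{Chain transitive sets for flows on flag bundles}, Forum Math. 19 (2007).

\bibitem{DKP} P.~Duarte, S.~Klein, M.~Poletti,
\emph{H\"older continuity of the Lyapunov exponents of linear cocycles over hyperbolic maps},
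arXiv:2110.10265.

\bibitem{DWW} A.~Dvoretzky, A.~Wald, J.~Wolfowitz,
\emph{Elimination of randomization in certain statistical decision procedures and zero-sum two-person
games}, Ann. Math. Statist. 22 (1951).

\bibitem{FM} C.~Freijo, K.~Marin,
\emph{Continuity of Lyapunov exponents for non-uniformly fiber-bunched cocycles}, arXiv:1910.14102.

\bibitem{Fur} H.~Furstenberg, \emph{Noncommuting random products},
Trans. Amer. Math. Soc. 108 (1963).

\bibitem{FK83} H.~Furstenberg, Y.~Kifer,
\emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem{LeP} \'E.~Le Page,
\emph{R\'egularit\'e du plus grand exposant caract\'eristique des produits de matrices al\'eatoires
ind\'ependantes et applications}, Ann. Inst. H. Poincar\'e Probab. Statist. 25 (1989).

\bibitem{PW} J.~Propp, D.~Wilson,
\emph{Exact sampling with coupled Markov chains and applications to statistical mechanics},
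Random Structures Algorithms 9 (1996).

\bibitem{Rue} D.~Ruelle, \emph{Ergodic theory of differentiable dynamical systems},
Publ. Math. IH\'ES 50 (1979).

\bibitem{VO} M.~Viana, K.~Oliveira, \emph{Foundations of ergodic theory},
Cambridge University Press, 2016.

\bibitem{VY} M.~Viana, J.~Yang, \emph{Continuity of Lyapunov exponents in the $C^0$ topology},
Israel J. Math. 229 (2019); arXiv:1612.09361.

\end{thebibliography}

\end{document}
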